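# The Rate of Binary Locally List-Decodable Codes

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the best rate of a binary code that is locally list decodable from a $\frac12-\epsilon$ fraction of errors, up to a factor of $O(\sqrt{\log(1/\epsilon)})$. Concatenation achieves rate $\Omega(\epsilon^3)$, and the only upper bound we are aware of is the list-decoding capacity $\Theta(\epsilon^2)$. We show that the correct exponent is 3. For fixed $\epsilon$, once the rate exceeds a constant times $\epsilon^3\sqrt{\log(1/\epsilon)}$, every decoder with list size $L$ must read $\Omega(n/\log 2L)$ of the $n$ received bits. The bound holds for nonlinear codes, and for adaptive, approximate and quantum decoders. The same method shows that balanced codes near the Gilbert–Varshamov bound cannot be locally list decoded substantially beyond the Johnson radius.

## 1 Introduction

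We study how much rate a binary code must give up in order to be list decodable with few queries. With no restriction on the decoder, the best rate at error fraction $\frac12-\epsilon$ is the capacity $1-H(\frac12-\epsilon)=\Theta(\epsilon^2)$, and random codes approach it with constant list size [22, 6]. Over large alphabets, locality costs essentially no rate: Hemenway, Ron-Zewi and Wootters [12] constructed locally list-decodable codes that come arbitrarily close to capacity, over an alphabet that grows as the gap shrinks. We show that for binary codes locality costs a factor of almost $1/\epsilon$.

**Local list decoding.** A local list decoder has query access to a received word $y$. It consists of $L$ procedures, and every message whose encoding is close to $y$ must be computed, one requested bit at a time, by one of them. The notion underlies the Goldreich–Levin theorem [8] and black-box hardness amplification [19]. In the second application the rate measures how much the truth table of the hard function grows, and it is enough to recover most of the message. Dikstein, Hopkins, Impagliazzo and Pitassi [5] take the rate and query complexity of such *approximate* locally list-decodable codes as their central question. They construct binary ones with constant rate and polylogarithmically many queries.

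**The $\epsilon^3$ barrier.** The standard way to obtain a binary code is concatenation. An adversary can spread its correlation with the codeword over all inner blocks, which forces inner rate $O(\epsilon^2)$. It can also concentrate the correlation on an $O(\epsilon)$ fraction of the blocks, which forces outer rate $O(\epsilon)$. The resulting rate $\Theta(\epsilon^3)$ is attained with polynomial-time decoding by Guruswami and Rudra [10, 11], and with local decoding by using [12] as the outer code. This reasoning concerns one construction. It leaves open whether other locally list-decodable codes reach rate $\Omega(\epsilon^2)$.

**Known limitations.** Grinberg, Shaltiel and Viola [9] and Ron-Zewi, Shaltiel and Varma [17] prove query lower bounds of order $1/\epsilon^2$ for decoders with constant error; see also [18]. These bounds apply even at very small rates. Bounds that depend on the rate were given by Katz and Trevisan [13] for exact decoding, and by Dikstein et al. [5] for approximate decoding of locally encodable codes. To our knowledge, for fixed $\epsilon$ and constant rate all earlier lower bounds are at most logarithmic in the block length. In particular, they allow capacity-achieving binary codes with polylogarithmically many queries.

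**Our contributions.** Our main result, Theorem 3.2, gives a linear query lower bound at every rate above $C\epsilon^3\sqrt{\log(1/\epsilon)}$, for an absolute constant $C$. Hence the optimal rate of binary local list decoding is $\epsilon^{3+o(1)}$. This settles the exponent. It does not settle the exact order of the rate, since a factor of $O(\sqrt{\log(1/\epsilon)})$ remains.

The theorem assumes nothing about the structure of the code or the running time of the decoder. It applies to every decoder whose expected outputs are bounded polynomials of low degree, and it allows $\epsilon$ to decrease with $n$. It does not rule out polynomial-time decoders that read the whole word. A second result, Theorem 3.1, gives a stronger bound for codes whose codewords are nearly orthogonal, such as those of Ta-Shma [20]. Table 1 summarizes the picture for general codes.

| Rate | Queries | Reference |
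|---|---|---|
| $\epsilon^3/15$ | $O(n^\tau)$ suffice, for every $\tau>0$ | [12] and concatenation (Proposition 3.3) |
| at least $C\epsilon^3\sqrt{\log(1/\epsilon)}$ | $\Omega(n)$ are necessary | **Theorem 3.2** |
| below $1-H(\frac12-\epsilon)$ | $n$ suffice | [22, 6] |
| above $1-H(\frac12-\epsilon)$ | no decoder exists | [22, 6] |

Table 1: List decoding of binary codes from a $\frac12-\epsilon$ fraction of errors, for small fixed $\epsilon$ and constant list size.

**Elements of the proof.** We give the decoder a word in which two codewords with unrelated messages are planted. The joint distribution is chosen so that, for low-degree tests, the two messages behave like independent samples from the same short list. Such samples coincide with noticeable probability, which is a contradiction.

The main step compares an exponential kernel, restricted to pairs of small overlap, with its Taylor truncation. This comparison comes from the low-degree likelihood ratio method [14] and the Franz–Parisi criterion of Bandeira et al. [1], which concern average-case testing; see [21] for estimation. The use of positive semidefinite kernels to bound codes goes back to Delsarte [4] and McEliece et al. [15]. What we add is an approximate Cauchy–Schwarz inequality that turns the comparison into a bound on worst-case list decoders for an arbitrary code. To reduce the loss from $\log(1/\epsilon)$ to its square root, we pass to a subcode by an energy increment, in the spirit of conditioning arguments such as [2], and then use dependent random choice [7].

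## 2 Background and Preliminaries

### 2.1 Definitions and Notation

**Codes:** A code is any map $\mathrm{Enc}:\{\pm1\}^k\to\{\pm1\}^n$. Its rate is $k/n$. For messages $m,m'$ we always write $c=\mathrm{Enc}(m)$ and $c'=\mathrm{Enc}(m')$. The code is *$\rho$-balanced* if $|\langle c,c'\rangle|\le\rho n$ whenever $m\neq m'$.

**Closeness:** A message $m$ is *close* to $y\in\{\pm1\}^n$ if $\langle c,y\rangle\ge2\epsilon n$. Equivalently, $c$ and $y$ differ in at most $(\frac12-\epsilon)n$ coordinates.

**Polynomials:** The degree of a function on $\{\pm1\}^n$ is the degree of its multilinear expansion. If the function takes values in $[-1,1]$, then so do the coefficients of this expansion. We write $\log$ for the base-2 logarithm and $\ln$ for the natural one.

### 2.2 Local List Decoding

Throughout, $Q$ and $L$ are positive integers.

**Definition 2.1** (Local list decoder [19]). *An $(\epsilon,Q,L)$-local list decoder is a random tuple $(A_1,\dots,A_L)$ of randomized oracle algorithms, each making at most $Q$ adaptive queries, with the following property. Whenever $m$ is close to $y$, with probability at least $1/2$ over the tuple there is an $\alpha\in[L]$ such that $\Pr[A_\alpha^y(j)=m_j]\ge2/3$ for all $j\in[k]$.*

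Some definitions include a preprocessing phase that also queries $y$. Each $A_\alpha$ can repeat that phase, so such decoders are covered by counting its queries in $Q$. Our lower bounds hold for the following weaker notion.

**Definition 2.2** (Polynomial decoder). *An $(\epsilon,Q,L)$-polynomial decoder with advantage $\gamma$ is a random array of functions $F_{\alpha,j}:\{\pm1\}^n\to[-1,1]$ of degree at most $Q$, for $\alpha\in[L]$ and $j\in[k]$, such that whenever $m$ is close to $y$,*
$$\Pr_F\Big[\exists\alpha:\ \sum_{j=1}^k m_jF_{\alpha,j}(y)\ge\gamma k\Big]\ge\frac12 .$$

A local list decoder gives a polynomial decoder with advantage $1/3$, by setting $F_{\alpha,j}(y)=\mathbb E[A_\alpha^y(j)]$. An approximate decoder that is correct on a $\frac{1+\gamma}2$ fraction of the bits has advantage $\gamma$. For quantum algorithms with $Q$ queries, the same construction gives degree at most $2Q$ [3].

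### 2.3 Local List Recovery

The following result is used only for the construction in Proposition 3.3. In local list recovery the oracle returns, for each coordinate, a list of at most $\ell$ symbols. The algorithms output message symbols, and the guarantee of Definition 2.1 is required for every message whose encoding lies in the lists on enough coordinates.

**Theorem 2.6** ([12]). *Fix $R_0,\eta,\tau\in(0,1)$ with $R_0+\eta<1$, and an integer $\ell\ge1$. There are a finite alphabet $\Sigma$ and an infinite family of codes $\Sigma^K\to\Sigma^N$ of rate at least $R_0$ that are locally list recoverable, with input lists of size $\ell$, from agreement on an $R_0+\eta$ fraction of the coordinates. The query complexity is $O(N^\tau)$ and the output list size is $O(1)$.*

### 2.4 Tools from Probability

We use Hoeffding's inequality in the following form. If $m$ is uniform in $\{\pm1\}^k$ and $v\in[-1,1]^k$, then $\Pr[\langle m,v\rangle\ge\theta k]\le e^{-\theta^2k/2}$ for all $\theta\ge0$.

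**Lemma 2.7.** *If a code has an $(\epsilon,Q,L)$-polynomial decoder with advantage $\gamma$, then for every $y$ the fraction of messages close to $y$ is at most $2Le^{-\gamma^2k/2}$.*

*Proof.* Fix $y$ and take $m$ uniform. By Hoeffding's inequality and a union bound over $\alpha$, the event in Definition 2.2 has probability at most $Le^{-\gamma^2k/2}$ over $m$ and $F$. Its probability is also at least half the fraction of close messages. $\square$

The next standard fact says that a majority of $r$ bits multiplies a small bias by about $\sqrt r$. It is proved in Appendix A.

**Lemma 2.8.** *Let $r$ be odd, and let $g_r(x)$ be the expected majority of $r$ independent $\pm1$ variables of mean $x$. There is a number $a_r\ge\sqrt{r/2}$ such that $|g_r(x)-a_rx|\le\frac12a_r\sqrt r\,x^2$ for all $x\in[-1,1]$.*

## 3 Our Bounds

We now state the results and outline the arguments. The proofs are in Sections 4 and 5.

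### 3.1 Planting Two Codewords

Let $\delta=4\epsilon$, and give a triple $(m,m',y)$ the weight
$$\prod_i(1+\delta c_iy_i)(1+\delta c'_iy_i).$$
Under the resulting distribution, $m$ and $m'$ are independent and identically distributed given $y$. So for any functions $f$ and $g$,
$$\mathbb E[f(m)g(y)]^2\le\mathbb E[f(m)f(m')]\cdot\mathbb E[g(y)^2]. \tag{1}$$
In words, any feature of $m$ that can be predicted from $y$ is correlated between $m$ and $m'$. There is no contradiction yet, because the pairs with $m=m'$ may carry most of the weight.

We therefore delete all pairs whose messages or codewords are noticeably correlated. Inequality (1) can then fail. The point is that it still holds approximately when $g$ has low degree.

To see why, sum the weights over $y$. This gives a constant times the kernel $e^{h\langle c,c'\rangle}$, where $h\approx\delta^2$. For a $\rho$-balanced code, the Taylor polynomial of degree $D\approx\epsilon^2\rho n$ approximates this kernel well on the surviving pairs. On the deleted pairs the polynomial is at most $(1/\epsilon)^{O(D)}$, and these pairs form a $2^{-\Omega(k)}$ fraction. So when $k\gg D\log(1/\epsilon)$, the kernel with the pairs deleted is close to the Taylor polynomial with no pairs deleted. That polynomial is a positive semidefinite kernel, which is all that (1) needs.

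We then take $f$ to be a product of $O(\log 2L)$ random message bits, and $g$ the product of the decoder's predictions for them.

**Theorem 3.1** (Balanced codes). *Let $0<\epsilon\le1/25$, $\gamma\in[\epsilon,1]$, $n\ge\epsilon^{-2}$ and $\rho\ge\epsilon^2$. Suppose that a $\rho$-balanced code has rate*
$$k/n\ \ge\ 10^4\,\gamma^{-4}\epsilon^2\rho\ln(1/\epsilon).$$
*Then every $(\epsilon,Q,L)$-polynomial decoder with advantage $\gamma$ satisfies*
$$Q\log(2L)\ >\ \frac{\gamma^4k}{12800\ln^2(1/\epsilon)}. \tag{2}$$

**Remark 3.1.** Random codes and Ta-Shma's codes [20] are $\rho$-balanced with rate $\rho^{2+o(1)}$. Their Johnson radius corresponds to $\epsilon=\Theta(\sqrt\rho)$, and Richelson and Roy [16] decode Ta-Shma's codes up to that radius in polynomial time. By Theorem 3.1, for fixed $\eta>0$ and small fixed $\rho$, no such family has a decoder with $Q\log(2L)=o(n)$ at $\epsilon=\rho^{1/2+\eta}$.

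### 3.2 General Codes

By Lemma 2.7, in any code with a decoder of moderate list size almost all pairs satisfy $|\langle c,c'\rangle|<2\epsilon n$. The argument above then bounds the rate by $O(\epsilon^3\log(1/\epsilon))$.

To improve this we show that typical overlaps are much smaller than $\epsilon n$. Suppose that a $2^{-\Theta(k/r)}$ fraction of the pairs had overlap $\theta n$. The coordinatewise majority of $r$ neighbors of a codeword would then have correlation about $\theta\sqrt r$ with a large set of codewords. This forces $\theta=O(\epsilon/\sqrt r)$. Majority amplifies only small biases, so we first pass to a subcode and subtract a suitable center.

**Theorem 3.2** (Main theorem). *Let $0<\epsilon\le1/25$, $\gamma\in[\epsilon,1]$ and $n\ge\epsilon^{-2}$. Suppose that a code has rate*
$$k/n\ \ge\ 2\cdot10^5\,\gamma^{-4}\epsilon^3\sqrt{\ln(1/\epsilon)}.$$
*Then every $(\epsilon,Q,L)$-polynomial decoder with advantage $\gamma$ satisfies (2).*

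We have not optimized the constants. The complementary construction is the usual concatenation [10] applied to Theorem 2.6. We verify it in Appendix A.

**Proposition 3.3.** *For fixed $0<\epsilon\le1/25$ and $\tau>0$ there is an infinite family of binary codes of rate at least $\epsilon^3/15$ with $(\epsilon,O(n^\tau),O(1))$-local list decoders.*

Combining the proposition with Theorem 3.2 for $\gamma=1/3$ gives the following.

**Corollary 3.4.** *Let $R_{\rm loc}(\epsilon)$ be the supremum of the asymptotic rates of infinite families of binary codes that have $(\epsilon,Q,L)$-local list decoders with $Q\log(2L)=o(n)$. For $0<\epsilon\le1/25$,*
$$\epsilon^3/15\ \le\ R_{\rm loc}(\epsilon)\ \le\ O\big(\epsilon^3\sqrt{\log(1/\epsilon)}\big).$$

## 4 Query Lower Bounds via Two Planted Codewords

**Global parameters:** Assume $0<\epsilon\le1/25$, $\gamma\in[\epsilon,1]$ and $n\ge\epsilon^{-2}$. Set
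$$\lambda=\ln\frac1\epsilon,\qquad\kappa=\frac{\gamma^4k}{40},\qquad D=\frac\kappa\lambda,\qquad\delta=4\epsilon,\qquad h=\operatorname{artanh}(\delta^2).$$
Then $\lambda>3$ and $h\le17\epsilon^2<1/24$.

**Standing assumption:** In Sections 4 and 5 we suppose, for a contradiction, that the code has an $(\epsilon,Q,L)$-polynomial decoder with advantage $\gamma$ that violates (2). That is, $Q\log(2L)\le\kappa/(320\lambda^2)$. Set
$$t=2\lceil\log L\rceil+8,\qquad d=tQ.$$
Since $t\le10\log(2L)$ and $Q\log(2L)\ge1$, we have
$$\lambda d\le D/32\qquad\text{and}\qquad\kappa\ge320\lambda^2. \tag{3}$$
Also $2L\le e^\kappa$ and $\gamma^2k/2\ge20\kappa$. So Lemma 2.7 gives, for uniform $m$,
$$\Pr_m[\langle c,y\rangle\ge2\epsilon n]\le e^{-6\kappa}\qquad\text{for every }y\in\{\pm1\}^n. \tag{4}$$

**Centered overlaps:** Given a center $\mu\in[-1,1]^n$, write $X(x,x')=\langle x-\mu,x'-\mu\rangle$.

Both theorems will follow from the next proposition.

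**Proposition 4.1.** *Suppose $\kappa\ge136\epsilon^4n$. Under the standing assumption, there is no set of messages $S$ with $|S|\ge e^{-2\kappa}2^k$ and center $\mu\in[-1,1]^n$ such that, for independent uniform $m,m'\in S$,*
$$\mathbb E\Big[\mathbf 1\{|\langle c,c'\rangle|<2\epsilon n\}\,e^{3h|X(c,c')|}\Big]\le e^{D/4}. \tag{5}$$

For the rest of this section we assume $\kappa\ge136\epsilon^4n$ and that such $S$ and $\mu$ exist. Unless stated otherwise, $m,m'$ are independent and uniform in $S$, and $\mathbb E_y$ is an average over uniform $y\in\{\pm1\}^n$.

### 4.1 The Planted Distribution

Let $G$ be the set of pairs $(m,m')\in S^2$ with
$$|\langle c,c'\rangle|<2\epsilon n\qquad\text{and}\qquad|\langle m,m'\rangle|\le\gamma^2k/2 .$$
Fix $m'$. Applying (4) with $y=\pm c'$ and Hoeffding's inequality with $v=\pm m'$, and accounting for the density of $S$, we get
$$\Pr[(m,m')\notin G]\le e^{2\kappa}\big(2e^{-6\kappa}+2e^{-5\kappa}\big)\le4e^{-3\kappa}. \tag{6}$$

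For $x\in\{\pm1\}^n$ define the positive function
$$\psi_x(y)=\frac1{\omega(x)}\prod_{i=1}^n(1+\delta x_iy_i),\qquad\text{where}\quad\omega(x)=(1-\delta^4)^{n/4}e^{h\langle x,\mu\rangle-h\|\mu\|_2^2/2}.$$
For $s=\pm1$ we have $1+\delta^2s=\sqrt{1-\delta^4}\,e^{hs}$. Therefore
$$\mathbb E_y[\psi_x(y)\psi_{x'}(y)]=\frac{\prod_i(1+\delta^2x_ix'_i)}{\omega(x)\omega(x')}=e^{hX(x,x')}. \tag{7}$$

Let $Z=\mathbb E[\mathbf 1_G\,e^{hX(c,c')}]$, which is positive by (6). The *planted distribution* $\pi$ on triples $(m,m',y)$ has density $\mathbf 1_G\,\psi_c(y)\psi_{c'}(y)/Z$ with respect to the uniform distribution on $S\times S\times\{\pm1\}^n$.

**Claim 4.2.** *Under $\pi$, the message $m$ is close to $y$ with probability at least $1/2$.*

*Proof.* Condition on $(m,m')\in G$. The coordinates of $y$ are then independent. The mean of $c_iy_i$ is $2\delta/(1+\delta^2)$ if $c_i=c'_i$, and $0$ otherwise. Hence $\langle c,y\rangle$ has mean
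$$\frac{\delta\,(n+\langle c,c'\rangle)}{1+\delta^2}\ge\frac{4\epsilon(1-2\epsilon)n}{1+16\epsilon^2}\ge3.5\,\epsilon n$$
and variance at most $n$. By Chebyshev's inequality it is below $2\epsilon n$ with probability at most $1/(2.25\,\epsilon^2n)<1/2$. $\square$

### 4.2 An Approximate Cauchy–Schwarz Inequality

Let $B(x)$ be the Hamming ball of radius $d$ around $x$. We first show that multiplying $\psi_x$ by a low-degree polynomial gives a combination of the functions $\psi_z$ for nearby $z$.

**Lemma 4.3.** *Let $P:\{\pm1\}^n\to[-1,1]$ have degree at most $d$. For every $x$ there are real coefficients $p(z)$ with*
$$P\cdot\psi_x=\sum_{z\in B(x)}p(z)\psi_z\qquad\text{and}\qquad\sum_z|p(z)|\le M:=e^{6\lambda d+D/100}.$$

*Proof.* In one coordinate,
$$y_i(1+\delta x_iy_i)=\frac{x_i(\delta+\delta^{-1})}2(1+\delta x_iy_i)+\frac{x_i(\delta-\delta^{-1})}2(1-\delta x_iy_i).$$
The absolute values of the two coefficients sum to $1/\delta$. Flipping one coordinate of $x$ multiplies $\omega(x)$ by at most $e^{2h}$.

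It follows that for $A\subseteq[n]$, the function $\psi_x(y)\prod_{i\in A}y_i$ is a combination of the $\psi_z$ with $z$ equal to $x$ outside $A$. Its coefficients have total absolute value at most $(e^{2h}/\delta)^{|A|}\le\epsilon^{-|A|}$. Summing over the monomials of $P$ gives
$$\sum_z|p(z)|\le\sum_{|A|\le d}\epsilon^{-|A|}\le\epsilon^{-6d}\sum_{A\subseteq[n]}\epsilon^{5|A|}\le e^{6\lambda d+\epsilon^5n}.$$
Finally, $\epsilon^5n\le\epsilon\kappa/136=\epsilon\lambda D/136\le D/100$. $\square$

Let $E(u)=\sum_{0\le w\le D}u^w/w!$ be the truncated exponential. The kernel $E(hX)$ is positive semidefinite. Indeed,
$$E(hX(x,x'))=\langle\phi(x),\phi(x')\rangle,\qquad\text{where}\quad\phi(x)=\bigoplus_{0\le w\le D}\sqrt{h^w/w!}\;(x-\mu)^{\otimes w}. \tag{8}$$
We measure its distance from the kernel restricted to $G$ by
$$\Delta=\mathbb E_{m,m'}\ \max_{z\in B(c),\,z'\in B(c')}\Big|\mathbf 1_G(m,m')\,e^{hX(z,z')}-E(hX(z,z'))\Big| .$$

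**Lemma 4.4.** *We have $\Delta\le5e^{d-3D/4}$ and $Z\ge1/2$.*

*Proof.* For every real $u$,
$$|e^u-E(u)|\le e^{-D}\sum_{w\ge0}\frac{(e|u|)^w}{w!}\le e^{-D+3|u|}$$
and
$$|E(u)|\le\epsilon^{-2D}\sum_{w\ge0}\frac{(\epsilon^2|u|)^w}{w!}=e^{2\kappa+\epsilon^2|u|}.$$

For the pairs in $G$ we use the first bound. Flipping one coordinate of either argument changes $X$ by at most $4$, so $|X(z,z')|\le|X(c,c')|+8d$. Since $24h\le1$, inequality (5) shows that these pairs contribute at most $e^{-D+d}e^{D/4}$ to $\Delta$.

For the pairs outside $G$ we use the second bound. We always have $|X|\le4n$, so $\epsilon^2h|X|\le68\epsilon^4n\le\kappa/2$. By (6), these pairs contribute at most $4e^{-3\kappa}e^{5\kappa/2}=4e^{-\kappa/2}\le4e^{-D}$. Adding the two contributions proves the bound on $\Delta$.

By (8), $Z\ge\|\mathbb E_m\phi(c)\|_2^2-\Delta$. The component $w=0$ of $\phi$ equals $1$, so $Z\ge1-\Delta$. By (3), $\Delta\le1/2$. $\square$

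Call a function $f(m,y)$ *admissible* if it takes values in $[-1,1]$ and has degree at most $d$ in $y$ for each $m$. For admissible $f,g$ write
$$[f,g]=\mathbb E_\pi[f(m,y)\,g(m',y)].$$

**Lemma 4.5.** *Let $\xi=10e^{-3\lambda d}$. All admissible $f,g$ satisfy $[f,f]+\xi\ge0$ and*
$$[f,g]\le\sqrt{([f,f]+\xi)([g,g]+\xi)}+\xi .$$

*Proof.* For each admissible $f$ and each $m\in S$, fix a representation $f(m,\cdot)\psi_c=\sum_{z\in B(c)}p_{f,m}(z)\psi_z$ from Lemma 4.3. Define the vector
$$u_f=Z^{-1/2}\,\mathbb E_m\sum_zp_{f,m}(z)\phi(z).$$
By (7) and (8),
$$Z\,[f,g]=\mathbb E_{m,m'}\sum_{z,z'}p_{f,m}(z)\,p_{g,m'}(z')\,\mathbf 1_G\,e^{hX(z,z')},$$
$$Z\,\langle u_f,u_g\rangle=\mathbb E_{m,m'}\sum_{z,z'}p_{f,m}(z)\,p_{g,m'}(z')\,E(hX(z,z')).$$
Hence, by Lemma 4.4 and (3),
$$\big|[f,g]-\langle u_f,u_g\rangle\big|\le M^2\Delta/Z\le10e^{13\lambda d-D/2}\le\xi .$$
This estimate also holds for the pairs $(f,f)$ and $(g,g)$. The lemma now follows from $\langle u_f,u_g\rangle\le\|u_f\|_2\|u_g\|_2$. $\square$

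### 4.3 Proof of Proposition 4.1

Draw $(m,m',y)$ from $\pi$, and draw the decoder's array $F$ independently. By Claim 4.2, the event in Definition 2.2 has probability at least $1/4$. We can therefore fix an array $F$ and an index $\alpha$ such that the functions $F_j=F_{\alpha,j}$ satisfy
$$\Pr_\pi\Big[\frac1k\sum_jm_jF_j(y)\ge\gamma\Big]\ge\frac1{4L}.$$

For $J=(j_1,\dots,j_t)\in[k]^t$ let
$$f_J(m,y)=\prod_{l=1}^tm_{j_l},\qquad g_J(m,y)=\prod_{l=1}^tF_{j_l}(y).$$
Both functions are admissible, since $d=tQ$. Take $J$ uniform and set $\zeta=\gamma^t/(4L)$. Because $t$ is even,
$$\mathbb E_J[f_J,g_J]=\mathbb E_\pi\Big(\frac1k\sum_jm_jF_j(y)\Big)^t\ge\zeta .$$
On the other hand, $\pi$ is supported on $G$ and $2^t\ge256L^2$, so
$$\mathbb E_J[f_J,f_J]=\mathbb E_\pi\Big(\frac{\langle m,m'\rangle}k\Big)^t\le\frac{\gamma^{2t}}{2^t}\le\frac{\zeta^2}{16}.$$
We also have $[g_J,g_J]\le1$. Since $d\ge t\ge8$ and $\gamma\ge\epsilon$,
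$$\xi\le10\,\epsilon^{3t}\le\frac{\gamma^{2t}}{2^t}\le\frac{\zeta^2}{16}.$$

Apply Lemma 4.5 to $f_J$ and $g_J$, and average over $J$ using the concavity of the square root. This gives
$$\zeta\le\sqrt{\frac{\zeta^2}8\cdot2}+\frac{\zeta^2}{16}<\zeta,$$
a contradiction. $\square$

## 5 Rate Bounds from the Overlap Distribution

It remains to find a set $S$ and a center $\mu$ that satisfy (5). We keep the parameters and the standing assumption of Section 4.

### 5.1 Warmup: Balanced Codes

*Proof of Theorem 3.1.* The hypothesis on the rate says that $\kappa\ge250\,\epsilon^2\rho\lambda n$. Since $\rho\ge\epsilon^2$, this is at least $136\epsilon^4n$. Take $S$ to be the set of all messages and $\mu=0$. The indicator in (5) vanishes when $m=m'$. For every other pair,
$$3h|X(c,c')|\le51\epsilon^2\rho n\le D/4 .$$
So (5) holds, contradicting Proposition 4.1. $\square$

### 5.2 A Subcode with Small Overlaps

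The following lemma uses only (4) and the fact that $\kappa\ge\lambda>3$.

**Lemma 5.1.** *There are a set of messages $S$ with $|S|\ge e^{-2\kappa}2^k$ and a center $\mu\in[-1,1]^n$ with $\|\mu\|_1\le3\epsilon n$ such that, for every odd positive integer $r\le\sqrt\kappa$,*
$$\Pr_{m,m'\in S}\Big[|X(c,c')|\ge\frac{25\epsilon n}{\sqrt r}\Big]\le2e^{-\kappa/r}.$$

*Proof.* For a nonempty set of messages $T$, let $\operatorname{def}(T)=\ln(2^k/|T|)$, and let $\mu_T$ be the average of $\mathrm{Enc}(m)$ over $m\in T$.

**First step: choosing the subcode.** Suppose $\operatorname{def}(T)\le4\kappa$. By (4), at most an $e^{-2\kappa}\le\epsilon$ fraction of $T$ is close to any given $y$. So $\langle\mu_T,y\rangle\le3\epsilon n$ for all $y\in\{\pm1\}^n$, and therefore
$$\|\mu_T\|_2^2\le\|\mu_T\|_1\le3\epsilon n. \tag{9}$$

Among the sets with $\operatorname{def}(T)\le4\kappa$, fix one that maximizes
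$$\frac{\|\mu_T\|_2^2}{3\epsilon n}-\frac{\operatorname{def}(T)}\kappa .$$
The maximum is nonnegative, as the set of all messages shows. The first term is at most $1$ by (9). Hence $\operatorname{def}(T)\le\kappa$. Define
$$\mu=\mu_T,\qquad S=\{m\in T:\ \langle c-\mu,\mu\rangle\ge-3\epsilon n/\kappa\}.$$
On $T$, the quantity $\langle c-\mu,\mu\rangle$ has mean zero and is at most $3\epsilon n$. So $|S|\ge|T|/(1+\kappa)$. Since $\ln(1+\kappa)\le\sqrt\kappa$,
$$\operatorname{def}(S)\le\operatorname{def}(T)+\sqrt\kappa\le2\kappa .$$

Now fix an odd $r\le\sqrt\kappa$ and put $s=\kappa/r$, so that $\sqrt3\le\sqrt\kappa\le s\le\kappa$. Call a set $N\subseteq S$ *large* if $|N|\ge e^{-s}|S|/2$. A large set has
$$\operatorname{def}(N)\le\operatorname{def}(T)+\sqrt\kappa+s+\ln2\le\operatorname{def}(T)+3s\le4\kappa .$$
The maximality of $T$ then gives $\|\mu_N\|_2^2-\|\mu\|_2^2\le9\epsilon n/r$. By the definition of $S$, every large $N$ therefore satisfies
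$$\|\mu_N-\mu\|_2^2=\|\mu_N\|_2^2-\|\mu\|_2^2-2\langle\mu_N-\mu,\mu\rangle\le\frac{9\epsilon n}r+\frac{6\epsilon n}\kappa\le\frac{15\epsilon n}r. \tag{10}$$

**Second step: a majority of neighbors.** Suppose the lemma fails for $r$. Then for some sign $\sigma\in\{\pm1\}$, more than an $e^{-s}$ fraction of the pairs in $S^2$ satisfy $\sigma X(c,c')\ge25\epsilon n/\sqrt r$. For $m\in S$, let $N(m)$ be the set of $m'\in S$ for which this inequality holds. Let $A$ be the set of $m\in S$ for which $N(m)$ is large. By averaging, $A$ is large too.

Consider the following experiment.

1. Draw $m$ uniformly from $A$.
2. Draw $m^1,\dots,m^r$ independently and uniformly from $N(m)$.
3. For each $l\in[r]$ and $i\in[n]$, independently draw a sign $b^l_i$ with mean $(\mathrm{Enc}(m^l)_i-\mu_i)/2$.
4. For each $i\in[n]$, let $y_i$ be the majority of $b_i^1,\dots,b_i^r$.

We bound $\sigma\,\mathbb E\langle c-\mu,y\rangle$ from below and from above.

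For the lower bound, condition on $m$ and let $v=\mu_{N(m)}-\mu$. By the definition of $N(m)$, we have $\sigma\langle c-\mu,v\rangle\ge25\epsilon n/\sqrt r$. For each $i$, the signs $b_i^1,\dots,b_i^r$ are independent with mean $v_i/2$, so $\mathbb E[y_i\mid m]=g_r(v_i/2)$. Using Lemma 2.8, the bound $|c_i-\mu_i|\le2$, and (10),
$$\begin{aligned}
\sigma\,\mathbb E[\langle c-\mu,y\rangle\mid m]
&\ge\frac{a_r}2\,\sigma\langle c-\mu,v\rangle-\frac{a_r\sqrt r}4\|v\|_2^2\\
&\ge\frac{a_r\epsilon n}{\sqrt r}\Big(\frac{25}2-\frac{15}4\Big)\ \ge\ \frac{8.75}{\sqrt2}\,\epsilon n\ >\ 6\epsilon n .
\end{aligned}$$

For the upper bound, compare with the experiment in which $m,m^1,\dots,m^r$ are independent and uniform in $S$, and steps 3 and 4 are unchanged. There $m$ is independent of $y$. So by (4), the event $\langle c,\sigma y\rangle\ge2\epsilon n$ has probability at most $e^{2\kappa}e^{-6\kappa}=e^{-4\kappa}$.

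The set $A$ and the sets $N(m)$ for $m\in A$ are all large. Hence the density of the actual experiment with respect to the comparison experiment is at most
$$(2e^s)^{r+1}\le\big(e^{3s/2}\big)^{2r}=e^{3\kappa}.$$
In the actual experiment the event therefore has probability at most $e^{-\kappa}\le\epsilon$, and so $\sigma\,\mathbb E\langle c,y\rangle\le3\epsilon n$. By (9), $|\langle\mu,y\rangle|\le3\epsilon n$. Thus $\sigma\,\mathbb E\langle c-\mu,y\rangle\le6\epsilon n$, which contradicts the lower bound. $\square$

### 5.3 The Full Bound

*Proof of Theorem 3.2.* The hypothesis on the rate says that
$$\kappa\ge5000\,\epsilon^3\sqrt\lambda\,n, \tag{11}$$
and in particular $\kappa\ge136\epsilon^4n$. Take $S$ and $\mu$ from Lemma 5.1. We verify (5).

Let $R$ be an odd integer in $[4\lambda,5\lambda]$. By (3), $R\le\sqrt\kappa$. For odd $r\le R$ put $x_r=25\epsilon n/\sqrt r$. Since $r\le5\lambda$, inequality (11) gives $\kappa\ge2236\,\epsilon^3\sqrt r\,n$. Together with $h\le17\epsilon^2$, this yields
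$$3\sqrt3\,hx_r\le\frac{2209\,\epsilon^3n}{\sqrt r}\le\frac\kappa r. \tag{12}$$

Write $X=X(c,c')$. If $|\langle c,c'\rangle|<2\epsilon n$, then
$$|X|\le|\langle c,c'\rangle|+2\|\mu\|_1+\|\mu\|_2^2\le11\epsilon n<x_1 .$$
So either $|X|<x_R$, or $x_r\le|X|<x_{r-2}$ for some odd $r$ with $3\le r\le R$.

In the first case, (12) gives $3h|X|\le\kappa/(\sqrt3R)\le D/6$. These pairs contribute at most $e^{D/6}$ to the expectation in (5).

In the second case, $x_{r-2}\le\sqrt3\,x_r$, so (12) gives $3h|X|\le\kappa/r$. By Lemma 5.1, this case has probability at most $2e^{-\kappa/r}$ for each $r$. Each of the $(R-1)/2$ values of $r$ thus contributes at most $2$.

The expectation in (5) is therefore at most $e^{D/6}+R$. By (3), $D\ge320\lambda\ge64R$, and so $e^{D/4}-e^{D/6}\ge D/12\ge R$. Hence (5) holds, contradicting Proposition 4.1. $\square$

## A Missing Proofs for Sections 2 and 3

### A.1 Proof of Lemma 2.8

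Write $r=2b+1$. The derivative of $g_r$ is $r$ times the probability that $2b$ of the variables are tied. Thus
$$g_r'(x)=a_r(1-x^2)^b,\qquad\text{where}\quad a_r=r\binom{2b}b4^{-b}.$$
We have $a_1=1$. For $b\ge1$, the bound $\binom{2b}b4^{-b}\ge1/(2\sqrt b)$ gives $a_r\ge\sqrt{r/2}$.

Now $g_r(0)=0$ and $0\le1-(1-x^2)^b\le\min(1,bx^2)$. Integrating, and bounding a minimum by the geometric mean,
$$|g_r(x)-a_rx|\le a_r\min\big(|x|,\,b|x|^3/3\big)\le a_r\sqrt{b/3}\;x^2\le\tfrac12a_r\sqrt r\,x^2 .\qquad\square$$

### A.2 Proof of Proposition 3.3

We may assume $\tau<1$. Take the outer code $\Sigma^K\to\Sigma^N$ from Theorem 2.6, with $R_0=\eta=\epsilon/2$ and $\ell=\lceil3/\epsilon^2\rceil$.

Let $n_0=\lceil4\epsilon^{-2}\ln|\Sigma|\rceil$, and choose an inner code $\Sigma\to\{\pm1\}^{n_0}$ uniformly at random. By Hoeffding's inequality and a union bound, the probability that some word has inner product at least $\epsilon n_0$ with the encodings of $\ell+1$ distinct symbols is at most
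$$2^{n_0}|\Sigma|^{\ell+1}e^{-(\ell+1)\epsilon^2n_0/2}\le2^{n_0}e^{-(\ell+1)\epsilon^2n_0/4}\le(2e^{-3/4})^{n_0}.$$
The probability that the inner code is not injective is at most $|\Sigma|^22^{-n_0}$. These two probabilities sum to less than $1$, so we can fix an inner code for which neither event occurs.

Place $\lfloor\log|\Sigma|\rfloor$ message bits in each outer message symbol, and concatenate the two codes. The block length is $n=Nn_0$, and the rate is at least
$$\frac\epsilon2\cdot\frac{\frac12\log|\Sigma|}{5\epsilon^{-2}\ln|\Sigma|}\ \ge\ \frac{\epsilon^3}{15}.$$

To decode, run the outer local list recovery algorithms. Answer each of their queries by reading the corresponding block of $y$ and listing all symbols whose inner encoding has inner product at least $\epsilon n_0$ with that block. Each such list has at most $\ell$ symbols.

If $\langle c,y\rangle\ge2\epsilon n$, then at least an $\epsilon$ fraction of the blocks of $c$ have inner product at least $\epsilon n_0$ with the corresponding blocks of $y$. So the outer codeword lies in the lists on at least an $R_0+\eta$ fraction of the coordinates, and Theorem 2.6 applies. The query complexity is $O(n_0N^\tau)=O(n^\tau)$ and the list size is $O(1)$. $\square$
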